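\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mr}{M_{\rm reg}}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Expanding K\"ahler-Ricci solitons]{Singular K\"ahler-Ricci flows and complete gradient expanding K\"ahler-Ricci solitons on non-compact varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify complete gradient expanding K\"ahler-Ricci solitons with proper potential and finite topological type, without any curvature assumption. The solitons are obtained from flows on a compactification, in classes containing larger and larger multiples of the divisor at infinity. The method extends to log terminal varieties and shows that every K\"ahler cone flows into a unique expanding soliton on its canonical model.
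\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Ricci solitons are the self-similar solutions of Hamilton's Ricci flow. Shrinking solitons describe how a singularity forms, and expanding solitons are expected to describe how the flow leaves it. A gradient expanding K\"ahler-Ricci soliton (GEKRS for short) is a K\"ahler metric $\omega$ on a connected complex manifold $M^n$, with a real function $f$, such that
\begin{equation}\label{soliton}
{\rm Ric}(\omega)+\omega=\ddb f,\qquad X=\nabla^{1,0}f\ \text{ is holomorphic}.
\end{equation}
If $\sigma_s$ is the flow of $V={\rm Re}\,X$, then $\omega_t=t\,\sigma_{-\log t}^*\omega$, $t>0$, is a K\"ahler-Ricci (KR) flow.

The first examples were found by ODE methods (cf. \cite{Cao, FIK, Li}). The best general result is due to Conlon--Deruelle \cite{CD} and Conlon--Deruelle--Sun \cite[Theorem A]{CDS}; see also \cite{CF}. They consider a K\"ahler cone with smooth link. It is the asymptotic cone of a complete GEKRS whose curvature decays quadratically with derivatives if and only if its canonical model is smooth, and the soliton is then unique in this class.

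This leaves two problems. The first is existence when the link or the canonical model is singular, as happens for flips in the program of Song--Tian \cite{ST}. The second is classification without curvature assumptions, which includes the question in \cite{CDS} of whether solitons are quasi-projective. For shrinking solitons there is now such a theory (cf. \cite{SZ, EZ, LZ}). For expanding solitons we know of one only in complex dimension one \cite{PT}.

The aim of this paper is to solve the first problem, and to solve the second for proper potentials and finite topological type. Our starting point is the exhaustion method of Wang--Zhu \cite{WZ} for toric shrinking solitons (see also \cite{CHTX}). They write $M=\bar M\setminus D$, solve singular equations on $\bar M$ in classes containing $kD$, and let $k\to\infty$. Completeness then comes from a gradient bound for a proper Hamiltonian. No model metric at infinity is needed, and so the method suits singular cones.

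Unlike shrinking solitons, expanding ones come in infinite-dimensional families, so we need a parameter. Normalize $f$ by $\Delta f+|\partial f|^2=f$. On any complete GEKRS the limit
\begin{equation}\label{rho}
\rho=\lim_{s\to\infty}e^{-s}f\circ\sigma_s
\end{equation}
exists. It is a nonnegative plurisubharmonic (psh) function, and $\omega_t\to\ddb\rho$ as currents when $t\to0$ (Lemma \ref{cone}). It satisfies
\begin{equation}\label{homog}
\rho\circ\sigma_s=e^s\rho,\qquad \rho\ \text{ is invariant under the flow of }{\rm Im}\,X .
\end{equation}
We call $\rho$ the \emph{cone potential}. On a manifold, a nonnegative psh function with \eqref{homog} is \emph{admissible} if $\log\rho$ has zero Lelong numbers outside a compact set. A projective compactification $\bar M=M\sqcup D$ is \emph{positive} if $V$ points towards $D$ and $K_{\bar M}+kD$ is ample for all large $k$. See Definitions \ref{positive} and \ref{admissible}.

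Our main result is the following classification.

\begin{theo}\label{main}
Let $M$ be a connected non-compact complex manifold and $X$ a holomorphic vector field with compact zero set.
\begin{enumerate}
\item If $M$ carries a complete GEKRS with vector field $X$ and proper potential $f$, then $(M,X)$ has a positive compactification. In particular $M$ is quasi-projective.
\item If $(M,X)$ has a positive compactification, then $\omega\mapsto\rho$ is a bijection from the set of such solitons onto the set of admissible functions.
\end{enumerate}
\end{theo}

When $f$ is proper, the zero set of $X$ is compact as soon as $M$ has finite Betti numbers, since a proper Hamiltonian bounded below is a perfect Morse--Bott function (cf. \cite{Fr}). It is also compact if the scalar curvature $R=\tr_\omega{\rm Ric}(\omega)$ is bounded, since $f=R+n$ at the zeros of $X$. The injectivity in (2) holds in complete generality.

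\begin{theo}\label{unique}
Two complete GEKRS on a complex manifold coincide if their flows have the same initial current $\ddb\rho$.
\end{theo}

The construction allows singularities. By an \emph{affine cone} we mean a normal affine variety $Y$ of positive dimension, with a torus action and a vector field $X$ of this action which has positive weights on the ideal of a fixed point $o$. Its canonical model is ${\rm Proj}_Y\bigoplus_m p_*\mathcal O(mK_{\tilde Y})$, where $p:\tilde Y\to Y$ is a resolution. By \cite{BCHM} this model exists. It has canonical singularities and relatively ample canonical class, and the torus acts on it.

\begin{theo}\label{cones}
Let $Y$ be an affine cone and $\rho$ a continuous psh function on $Y$ which satisfies \eqref{homog} and is positive off $o$. Let $\pi:M\to Y$ be an equivariant surjective projective morphism, with $M$ log terminal and $K_M$ $\pi$-ample; for instance, the canonical model. Then $M$ carries a unique proper singular KR expander (Definition \ref{singular}) with vector field $X$ and cone potential $\rho\circ\pi$. It is a complete GEKRS if $M$ is smooth. As $t\to0$, $\omega_t$ converges locally smoothly on any open subset of $\Mr$ where $\rho\circ\pi$ is smooth and strictly psh.
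\end{theo}

We first truncate $\rho$ to a function of logarithmic growth, and run the KR flow from it on $\bar M$, in classes of the form $tK_{\bar M}+akD$. Next we prove estimates independent of $k$. The main one is a lower bound which grows faster than any multiple of the logarithm. It makes the limit a maximal solution, and hence self-similar. Finally, the same bound shows that $f$ is proper, and $|\partial f|^2\le f$ gives completeness.

The hypothesis on the zeros of $X$ cannot be dropped. In contrast to the shrinking case \cite{SZ}, there is a complete GEKRS with proper potential and $b_2=\infty$ (Theorem \ref{infinite}). For solitons of infinite type or with non-proper potential we prove uniqueness but give no classification. We also do not study the metric at the singular points of $M$.

Here is the plan. Section 2 contains the equations, a comparison principle and the proof of Theorem \ref{unique}. Section 3 fixes the setting and states the existence result, Theorem \ref{existence}, which is proved in Sections 4--6. Theorem \ref{main} is proved in Section 7 and Theorem \ref{cones} in Section 8. The appendix gives examples, and continues shrinking solitons with birational Fano fibration through their singular time.

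\medskip
\noindent\textbf{Note.} The estimates in Section 5 adapt those for weak KR flows on compact varieties \cite{ST, BG, GZ, DL}; the new point is their uniformity in $k$. The principle that complete solutions are maximal comes from Topping's work on surfaces \cite{To}. Compactifications were recently used by Liu \cite{Liu} to construct Ricci-flat metrics with singular asymptotic cones.

\section{Singular K\"ahler-Ricci expanders}

\subsection{Complex Monge-Amp\`ere equations associated to \eqref{soliton}}

A \emph{weight} on $tK_M$ is given in each coordinate chart by a real function, and these functions differ by $t\log|{\rm Jac}|^2$ on overlaps. For $t=1$ we write $e^\Phi$ for the global volume form $e^{\Phi}(\ddb|z|^2)^n$. The difference of two weights on the same bundle is a function, and so is $V\Phi=\frac d{ds}\big|_{s=0}\sigma_s^*\Phi$. We put $\Delta=\tr_\omega\ddb$.

Let $\Phi$ be a smooth weight on $K_M$, invariant under ${\rm Im}\,X$, with $\omega=\ddb\Phi>0$. Locally $V\Phi=X(\Phi)+{\rm div}X$, so $X=\nabla^{1,0}(V\Phi)$. Hence \eqref{soliton} is equivalent, through $e^\Phi=e^f\omega^n$ and after adding a constant to $f$, to
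\begin{equation}\label{MA}
(\ddb\Phi)^n=e^{\Phi-f},\qquad f=V\Phi .
\end{equation}
Applying $V$ and using $Vf=|\partial f|^2$, we get $\Delta f+|\partial f|^2=f$. On a complete GEKRS the field $V$ is complete \cite{Zh} and $\Delta f=R+n\ge0$ \cite{PRS}. Thus
\begin{equation}\label{grad}
|\partial f|^2\le f .
\end{equation}
Conversely, if \eqref{grad} holds and $f$ is proper, then $\sqrt{1+f}$ is a proper Lipschitz function, so $\omega$ is complete.

\begin{defi}\label{singular}
Let $M$ be a log terminal variety with a complete holomorphic vector field $X$. A singular KR expander is a locally bounded psh weight $\Phi$ on $K_M$, invariant under ${\rm Im}\,X$, which is smooth on $\Mr$ and satisfies \eqref{MA} and \eqref{grad} there. It is proper if the sublevel sets of $f$ are relatively compact in $M$.
\end{defi}

For psh weights $\Phi_t$ on $tK_M$ we write the KR flow as
\begin{equation}\label{flow}
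(\ddb\Phi_t)^n=t^ne^{\dot\Phi_t}.
\end{equation}
A smooth psh family is a \emph{subsolution} if $\ge$ holds in \eqref{flow}. It \emph{starts below} $\rho$ if $\limsup_{(y,t)\to(x,0)}\Phi_t(y)\le\rho(x)$ for all $x$, in local coordinates. For $\Phi_t=t\sigma_{-\log t}^*\Phi$ and $f=V\Phi$ we have
\begin{equation}\label{derivs}
\dot\Phi_t=\sigma_{-\log t}^*(\Phi-f),\qquad \ddot\Phi_t=-t^{-1}\sigma_{-\log t}^*(f-Vf).
\end{equation}
So \eqref{MA} is equivalent to \eqref{flow}, and \eqref{grad} is equivalent to the concavity of $\Phi_t$ in $t$.

\begin{lem}\label{cone}
Suppose that $V$ is complete and that \eqref{MA} and \eqref{grad} hold on a manifold. Then the limit \eqref{rho} exists, is psh, and satisfies \eqref{homog} and $0\le\rho\le f$. For $0<t<1$,
\begin{equation}\label{split}
\Phi_t=t\Phi+(1-t)F_t,
\end{equation}
where the smooth functions $F_t\le f$ decrease to $\rho$ as $t\downarrow0$. In particular $\Phi_t$ starts below $\rho$.
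\end{lem}

\begin{proof}
By \eqref{grad}, $e^{-s}f\circ\sigma_s$ is nonnegative and decreasing in $s$. For $t=e^{-s}$, \eqref{split} holds with
\[
F_t=\int_0^sf\circ\sigma_r\,dr\Big/\int_0^se^r\,dr .
\]
These weighted averages of $e^{-r}f\circ\sigma_r$ decrease to $\rho$. Since $\ddb F_t\ge-\frac t{1-t}\omega$, the limit is psh. Property \eqref{homog} is clear from \eqref{rho}.
\end{proof}

\subsection{Uniqueness of solutions}

We need two forms of the maximum principle.

\begin{lem}\label{upper}
Let $\Psi_t$ be a subsolution near a closed coordinate ball $\bar B$ of center $x$ and radius $\delta$, which starts below $\rho$. Then
\[
\Psi_t(x)\le\sup_{\bar B}\rho+nt\log\frac{n+1}{\delta^2}.
\]
\end{lem}

\begin{proof}
The function $P=-(n+1)\log(1-|z-x|^2/\delta^2)+n\log\frac{n+1}{\delta^2}$ solves $(\ddb P)^n=e^P$. If $\Psi_t-tP-\sup_{\bar B}\rho-\e t$ were positive at some time $t_1$, its maximum over $B\times(0,t_1]$ would be attained. There $\ddb\Psi_t\le t\ddb P$, so $\dot\Psi_t\le P$. This contradicts $\dot\Psi_t\ge P+\e$.
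\end{proof}

\begin{lem}\label{compare}
On a complex manifold $U$, let $\Phi_t$ $(0<t<1)$ and $\Psi_t$ $(0<t\le t_1<1)$ solve \eqref{flow}. Suppose that $\Psi_t$ starts below $\rho$, and that $\Phi_t\ge(1-t)\rho+t\Theta$ for a smooth psh weight $\Theta$ on $K_U$. For $0<\e<1$ put
\[
\tau=\e+(1-\e)t,\qquad \psi=(1-\e)\Psi_t+\e\Theta-\Phi_\tau .
\]
Suppose that for each $\e$ there is a continuous function $\beta\ge0$ on $U\times[0,t_1]$ such that
\begin{enumerate}
\item[(a)] $\{\psi\ge0,\ \beta\le L\}$ is relatively compact in $U\times[0,t_1]$ for every $L$;
\item[(b)] $-\dot\beta$, $|\partial\beta|^2$ and $\Delta\beta$, computed with $\omega_\tau=\ddb\Phi_\tau$, are at most a constant $C$, in the sense of smooth upper support functions.
\end{enumerate}
Then $\Psi_t\le\Phi_t$.
\end{lem}

\begin{proof}
Adding a positive multiple of $t$ to $\beta$, we may assume $\dot\beta>C+\sqrt{nC}$. Let
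\[
a_\e(t)=n\int_0^t\log\Big(1+\frac{\e}{(1-\e)r}\Big)dr,\qquad H=\psi-a_\e+\log(1-\beta/L)\quad\text{on }\{\beta<L\}.
\]
The upper limit of $\psi$ at any point with $t=0$ is at most $0$. So if $H$ is positive somewhere, then by (a) it attains its maximum at a point with $t>0$. At this point, with $y=(L-\beta)^{-1}$,
\[
\dot\psi-\dot a_\e\ge y\dot\beta,\qquad \Delta\psi\le C(y+y^2).
\]
On the other hand $(1-\e)\ddb\Psi_t\le\omega_\tau+\ddb\psi$. By \eqref{flow} and the inequality of arithmetic and geometric means,
\[
\dot\psi=(1-\e)(\dot\Psi_t-\dot\Phi_\tau)\le\dot a_\e+n\log\Big(1+\frac Cn(y+y^2)\Big)\le\dot a_\e+(C+\sqrt{nC})\,y .
\]
Here we used $\log(1+a+b)\le a+\sqrt b$. This is a contradiction, so $H\le0$. Let $L\to\infty$ and then $\e\to0$. Since $a_\e\to0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Let $\Phi_t,\Phi'_t$ be the two flows and $\rho,\rho'$ their cone potentials. Then $h=\rho'-\rho$ is pluriharmonic, so $\Psi_t=\Phi_t'-h$ solves \eqref{flow} and starts below $\rho$. By \eqref{split} we may take $\Theta=\Phi$ in Lemma \ref{compare}.

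Let $d$ be the $\omega$-distance from a point. By \eqref{grad}, $|V|\le C(1+d)$. By \eqref{soliton} the Bakry--\'Emery Ricci tensor of the measure $e^f\omega^n$ is bounded below. The mean curvature comparison of \cite{WW} therefore gives $(\Delta+V)d\le C(1+d)$ on $\{d\ge1\}$, in the sense of support functions. Hence $b=\log(1+d^2)$ is proper and satisfies
\begin{equation}\label{b}
|\partial b|^2\le C,\qquad \Delta b\le C,\qquad |Vb|\le C .
\end{equation}
Since $\omega_\tau=\tau\sigma_{-\log\tau}^*\omega$ and $\e\le\tau\le1$, the function $\beta=b\circ\sigma_{-\log\tau}$ satisfies (a) and (b). Thus $\Phi'_t-h\le\Phi_t$. By symmetry equality holds. So $\omega_t'=\omega_t$, and we let $t\to1$.
\end{proof}

\section{Setting on non-compact varieties}

\begin{defi}\label{positive}
A positive compactification of $(M,X)$ is a normal projective variety $\bar M$ with log terminal singularities, together with an effective Cartier divisor $D\ne0$, such that $M=\bar M\setminus D$ and
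\begin{enumerate}
\item $X$ generates a complex one-parameter group of automorphisms of $(\bar M,D)$;
\item for some smooth Hermitian metric on $\mathcal O(D)$, the function $\ell=-\log|s_D|^2$ satisfies $V\ell>0$ along $D$;
\item $K_{\bar M}+kD$ is ample for all integers $k\ge N_0$, where $N_0$ is a positive integer.
\end{enumerate}
\end{defi}

By (1), $V\ell$ extends continuously to $\bar M$, so (2) makes sense. By (3), $D$ is nef. We normalize $\ell\ge0$. Fix a smooth weight $\log\mu$ on $K_{\bar M}$, with volume form $\mu$ and curvature $\chi$. Then $V\log\mu$ is bounded.

\begin{defi}\label{admissible}
A psh function $\rho\ge0$ on $M$ with \eqref{homog} is admissible if, outside some compact set, $\rho^{-q}$ is locally $\mu$-integrable for all $q>0$.
\end{defi}

For a local holomorphic function $h$, \eqref{homog} shows that $|e^h|^2\rho$ is the pull-back of $\rho$ by the holomorphic map $x\mapsto\exp(h(x)X)x$. So it is psh for every $h$, which means that $\log\rho$ is psh. By Skoda's theorem \cite{Sk}, on a manifold the integrability in Definition \ref{admissible} is equivalent to the vanishing of the Lelong numbers of $\log\rho$.

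\begin{theo}\label{existence}
Let $(M,X)$ have a positive compactification and let $\rho$ be admissible. Then there is a unique proper singular KR expander on $M$ with vector field $X$ and cone potential $\rho$.
\end{theo}

Choose $\ell_0$ and an integer $a\ge1$ such that, on $\{\ell\ge\ell_0\}$, $V\ell\ge1/a$ and all $\rho^{-q}$ are locally integrable. Every point of this set has the form
\begin{equation}\label{end}
x=\sigma_s(y),\qquad \ell(y)=\ell_0,\quad s\ge0,\qquad s/a\le\ell(x)\le C(1+s).
\end{equation}
For integers $k\ge1$ set
\[
\rho_k=\rho\ \text{ on }\{\rho\le k\},\qquad \rho_k=k+k\log(\rho/k)\ \text{ on }\{\rho\ge k\}.
\]
This is a convex increasing function of $\log\rho$, hence psh, and $0\le\rho_k\uparrow\rho$.

\begin{lem}\label{moments}
We have $\rho_k\le ak\ell+C_k$. For each $N$ there is $k_N>N$ such that $e^{N\ell-\rho_{k_N}}\in L^q(\mu)$ for all $q<\infty$.
\end{lem}

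\begin{proof}
By \eqref{homog} and \eqref{end}, $\rho\le Ce^{a\ell}$, which gives the first claim. Let $K$ be the compact set of points \eqref{end} with $s\le1$. We have $e^{-\rho_k}\le C_k\rho^{-k}$ and $\sigma_j^*\mu\le e^{Cj}\mu$. So for $q\ge1$ and integers $j\ge0$,
\[
\int_{\sigma_j(K)}e^{q(N\ell-\rho_k)}\mu\le C_{k,q,N}\,e^{j(CqN+C-qk)}\int_K\rho^{-qk}\mu .
\]
This is summable in $j$ if $k>C(N+1)$. On $\{\ell\le\ell_0\}$ the integrand is bounded, and $\mu$ has finite mass.
\end{proof}

\section{Construction of approximate flows}

Let $W\to\bar M$ be a log resolution obtained by blow-ups over the singular locus. We keep the same notation for pull-backs. There is an effective $\mathbb Q$-divisor $E$, whose support is the preimage of the singular locus, such that $K_{\bar M}+N_0D-E$ is ample on $W$. Thus for a suitable $\gamma=\log|s_E|^2\le0$, the weight
\begin{equation}\label{Theta}
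\Theta=\log\mu+N_0\ell+\gamma\quad\text{on }\Mr=W\setminus(D\cup E)
\end{equation}
has as its curvature the restriction of a K\"ahler form $\omega_W$ on $W$. The function $\ell-\gamma$ is proper on $\Mr$.

Write $\mu=e^{\psi^+-\psi^-}\omega_W^n$, where $\psi^\pm=\sum a_i^\pm\log|s_{E_i}|^2$ up to smooth terms, with $a_i^\pm\ge0$ and $a_i^-<1$. Replacing $|s_{E_i}|^2$ by $|s_{E_i}|^2+\e$, for $0<\e\le1$, gives smooth functions $\psi_\e^\pm$ and a smooth volume form $\mu_\e$. For some $p>1$, uniformly in $\e$,
\begin{equation}\label{psi}
\ddb\psi_\e^\pm\ge-C\omega_W,\qquad \psi_\e^\pm\le C,\qquad \psi_\e^-\ge C(\gamma-1),\qquad\|e^{-\psi_\e^-}\|_{L^p}\le C .
\end{equation}

We use the following known results.
\begin{enumerate}
\item[(F1)] On $W$, every psh potential in a K\"ahler class is a decreasing limit of smooth ones \cite{BK}.
\item[(F2)] Let $\theta_t$, $0\le t\le1$, be an affine path of closed forms on $W$ lying in K\"ahler classes. Then $(\theta_t+\ddb\phi_t)^n=e^{\dot\phi_t}\mu_\e$ has a smooth K\"ahler solution on $[0,1]$ from any smooth K\"ahler potential \cite{TZ, BG}.
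\item[(F3)] Let $\theta$ be cohomologous to a smooth semipositive form of positive volume. If $\theta+\e\omega_W+\ddb v>0$ has volume density bounded in some $L^p$, $p>1$, then the oscillation of $v$ is bounded independently of $\e$ \cite{EGZ, DP}.
\item[(F4)] For the equation in (F2), local bounds on the potential and two-sided local bounds on the metric imply interior bounds of all orders, in terms of local bounds on the data (parabolic Evans--Krylov theory, cf. \cite{BG}).
\end{enumerate}

Put $m=ak$ and let $\eta=\ddb\ell$, a smooth form on $W$. The form $\theta_t=t\chi+m\eta+\e\omega_W$ lies in a K\"ahler class for $m\ge N_0$ and $0\le t\le1$. By Lemma \ref{moments}, $\rho_k-m\ell$ extends to an $m\eta$-psh function on $W$. Using (F1) with $\e/2$, choose smooth $\phi_0=\phi_0^{k,\e}\ge\rho_k-m\ell$ with $\theta_0+\ddb\phi_0>0$, which converge to $\rho_k-m\ell$ in $L^1$ as $\e\to0$. Let $\phi_t$ be given by (F2), and set
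\[
\varphi_t=m\ell+\phi_t-n(t\log t-t).
\]
Then on $W\setminus D$,
\begin{equation}\label{approx}
\omega_t=t\chi+\e\omega_W+\ddb\varphi_t,\qquad \omega_t^n=t^ne^{\dot\varphi_t}\mu_\e,\qquad\varphi_0\ge\rho_k\ge0 .
\end{equation}

\section{A priori estimates and local convergence}

The goal of this section is the following theorem.

\begin{theo}\label{limit}
For each large $k$, the weights $t\log\mu+\varphi_t$ subconverge as $\e\to0$, locally smoothly on $\Mr\times(0,1)$, to a solution $\Phi^k_t$ of \eqref{flow}. A subsequence of the $\Phi_t^k$ converges in the same sense to a solution $\Phi_t$. All these solutions are concave in $t$ and start below $\rho$. Moreover, for every integer $N\ge N_0$,
\begin{align}
\Phi_t^k-t\log\mu&\le ak\ell+C_k,\label{growth}\\
\Phi_t-t\log\mu&\ge(1-t)\rho+t(N\ell-C_N).\label{lower}
\end{align}
\end{theo}

Below, constants do not depend on $\e$, and depend on $k$ only when this is indicated.

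\subsection{Concavity in time}

\begin{lem}\label{concave}
The function $\varphi_t$ is concave in $t$. In particular $t\dot\varphi_t\le\varphi_t-\varphi_0\le\varphi_t$.
\end{lem}

\begin{proof}
We have $\ddot\phi=\tr_{\omega_t}\dot\omega_t$, and hence $(\partial_t-\Delta)\ddot\phi=-|\dot\omega_t|^2\le-\ddot\phi^2/n$. The maximum principle gives $\ddot\phi\le n/t$, that is, $\ddot\varphi\le0$.
\end{proof}

\subsection{$C^0$-estimate}

The barrier below is modeled on one in \cite{GZ}. We build it in a class which does not depend on $k$.

\begin{prop}\label{c0}
For integers $N\ge N_0$ and $k\ge k_N$,
\[
\varphi_t\ge(1-t)\rho_k+t(N\ell-C_N),\qquad 0\le t\le1 .
\]
\end{prop}

\begin{proof}
Since $m>N$, the function $e^{N\ell-\varphi_0}=|s_D|^{2(m-N)}e^{-\phi_0}$ is smooth on $W$. By Yau's theorem \cite{Yau} there are $c>0$ and a smooth K\"ahler potential $v$ with
\[
(\chi+N\eta+\e\omega_W+\ddb v)^n=c\,(1+e^{N\ell-\varphi_0})\mu_\e,\qquad\sup v=0 .
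\]
We have $e^{N\ell-\varphi_0}\le e^{N\ell-\rho_{k_N}}$. The last function lies in every $L^q(\mu)$ by Lemma \ref{moments}. By H\"older's inequality it lies in every $L^q(\omega_W^n)$, because a small power of $e^{-\psi^+}$ is integrable. Together with \eqref{psi}, this shows that $|\log c|\le C_N$ and that the right side is bounded in some $L^{p'}$, $p'>1$. So $v\ge-C_N$ by (F3).

Let $u_t=(1-t)\varphi_0+t(N\ell+v+\log c)$. Off $D$,
\[
t\chi+\e\omega_W+\ddb u_t\ge t(\chi+N\eta+\e\omega_W+\ddb v).
\]
The $n$-th power of the left side is therefore at least $t^nc\,e^{N\ell-\varphi_0}\mu_\e\ge t^ne^{\dot u_t}\mu_\e$. The difference $u_t-\varphi_t$ is a continuous function on $W\times[0,1]$, vanishing at $t=0$, minus $t(m-N)\ell$. So for $\delta>0$, a positive maximum of $u_t-\varphi_t-\delta t$ would be attained off $D$ with $t>0$. There \eqref{approx} gives $\dot u_t\le\dot\varphi_t$, a contradiction. Hence $u_t\le\varphi_t$.
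\end{proof}

\subsection{$C^2$-estimate}

Write $T=\tr_{\omega_W}\omega_t$ and $S=\tr_{\omega_t}\omega_W$.

\begin{prop}\label{c2}
There are constants $A,C$ such that $t\log T\le A\varphi_t+C(1-\gamma)$ for all $k\ge k_{3N_0}$.
\end{prop}

\begin{proof}
Put
\[
F=\log\frac{\omega_t^n}{\omega_W^n}=\dot\varphi_t+n\log t+\psi_\e^+-\psi_\e^- .
\]
We have the elementary inequalities $1/T\le S$, $T\le e^FS^{n-1}$ and $-F\le n\log S$. The Aubin--Yau inequality reads $\Delta\log T\ge T^{-1}\Delta_{\omega_W}F-CS$. Also $\partial_tT=\tr_{\omega_W}\chi+\Delta_{\omega_W}\dot\varphi_t$. As in \cite[Appendix B]{BBEGZ}, \eqref{psi} gives $T^{-1}\Delta_{\omega_W}\psi_\e^-\le\Delta\psi_\e^-+CS$. Therefore
\[
(\partial_t-\Delta)(\log T+\psi_\e^-)\le C_0S .
\]
Note that $m$ does not enter this computation. Take $A=C_0+2$ and
\[
G=t(\log T+\psi_\e^-)-A\big(\varphi_t-t(N_0\ell+\gamma)\big).
\]
This function is upper semicontinuous on $W\times[0,1]$. It is at most $0$ at $t=0$, and equals $-\infty$ on $D\cup E$ for $t>0$. If its maximum is positive, it is thus attained in $\Mr\times(0,1]$. By \eqref{Theta} and \eqref{approx}, $\Delta(\varphi_t-t(N_0\ell+\gamma))=n-(t+\e)S$. So at the maximum point
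\[
0\le\log T+\psi_\e^--2tS-A\dot\varphi_t+A(N_0\ell+\gamma)+An .
\]
Let $w=1+\ell-\gamma$. By \eqref{psi}, $-\dot\varphi_t\le-F+Cw$. The elementary inequalities now give $2tS\le C\log^+S+Cw$, whence $S\le Cw/t^2$. By Lemma \ref{concave},
\[
t(\log T+\psi_\e^-)\le t\dot\varphi_t+Ct+(n-1)t\log S\le\varphi_t+Ct\log w+C .
\]
Proposition \ref{c0} with $N=3N_0$ gives $(A-1)\varphi_t\ge t(AN_0+1)\ell-C$. Hence at the maximum point
\[
G\le t(\gamma-\ell+C\log w)+C\le C .
\]
So $G\le C$ everywhere, and the proposition follows from \eqref{psi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Let $\bar B\subset\Mr$ be a coordinate ball of center $x$ and radius $\delta$, and write $\omega_W=\ddb h$ near it. Since $\mu_\e/\mu\to1$ on $\bar B$, there are constants $c_\e\to0$ such that $t\log\mu+\varphi_t+\e h-c_\e t$ is a subsolution there. Lemma \ref{upper} and Hartogs' lemma for $\varphi_0$ give
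\begin{equation}\label{ub}
(t\log\mu+\varphi_t)(x)\le\sup_{\bar B}\rho+nt\log\frac{n+1}{\delta^2}+o(1)\qquad(\e\to0).
\end{equation}
Applying this argument to the balls inside a fixed larger ball, we get local upper bounds for $\varphi_t$ which do not depend on $k$, once $\e$ is small. Proposition \ref{c0} gives lower bounds. By concavity, $\dot\varphi_t$ is then bounded on compact subsets of $\Mr\times(0,1)$. On such sets, Proposition \ref{c2} and \eqref{approx} bound $\omega_t$ from above and below. So (F4) allows us to pass to both limits.

Concavity passes to the limits, and \eqref{lower} follows from Proposition \ref{c0}. The limits satisfy \eqref{ub} without the error term, so they start below the upper semicontinuous function $\rho$. Finally, the functions $\phi_t$ are $C_k\omega_W$-psh on the compact manifold $W$ and are uniformly bounded above on a ball. Hence $\phi_t\le C_k$ on $W$, which is \eqref{growth}.
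\end{proof}

\section{Self-similarity and completeness of the limit}

\begin{prop}\label{similar}
There is a smooth weight $\Phi$ on $K_{\Mr}$, invariant under ${\rm Im}\,X$, such that the solution in Theorem \ref{limit} is $\Phi_t=t\sigma_{-\log t}^*\Phi$.
\end{prop}

\begin{proof}
Let $g$ belong to the complex one-parameter group of $X$. Then $\rho\circ g=\lambda\rho$ for some $\lambda>0$. Consider
\[
\Psi_t=\lambda^{-1}g^*\Phi^k_{\lambda t},\qquad 0<t\le t_1<\min(1,\lambda^{-1}).
\]
It solves \eqref{flow} on $\Mr$ and starts below $\rho$. Since $g$ is an automorphism of $(\bar M,D)$, \eqref{growth} gives $\Psi_t-t\log\mu\le C'(1+\ell)$, where $C'$ depends on $k$ and $g$.

We apply Lemma \ref{compare} with the weight $\Theta-C_{N_0}$ from \eqref{Theta}, which is allowed by \eqref{lower}. Using \eqref{lower} again, together with $\tau\ge\e$, we get for every $N\ge N_0$
\[
\psi\le(C'+N_0-\e N)\ell+\e\gamma+C'_N .
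\]
For large $N$ this shows that $\ell-\gamma$ is bounded on $\{\psi\ge0\}$. So we may take $\beta=0$, and we obtain $\Psi_t\le\Phi_t$.

Letting $k\to\infty$ gives $\lambda^{-1}g^*\Phi_{\lambda t}\le\Phi_t$. The same inequality for $g^{-1}$ gives equality. Thus $\Phi=t^{-1}\sigma_{\log t}^*\Phi_t$ is independent of $t$ and invariant under ${\rm Im}\,X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
By \eqref{derivs} and the concavity of $\Phi_t$, the weight $\Phi$ satisfies \eqref{MA} and \eqref{grad}. The flow starts below $\rho$ and satisfies \eqref{lower}, so $\Phi_t\to\rho$ pointwise. Hence the cone potential is $\rho$. Letting $t\to1$ in \eqref{lower} gives
\begin{equation}\label{superlog}
\Phi-\log\mu\ge N\ell-C_N\qquad\text{for all }N\ge N_0 .
\end{equation}
A psh function on the regular part of a normal variety extends to a psh function on the variety \cite{GR}. So $\Phi$ is a locally bounded psh weight on $K_M$.

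Since $Vf\ge0$, at a regular point $x=\sigma_s(y)$ as in \eqref{end} we have
\[
sf(x)\ge(\sigma_s^*\Phi-\Phi)(y)\ge N\ell(x)-C_N-C(1+s)\ge(N/a-C)s-C_N-C .
\]
Thus $\liminf_{\ell\to\infty}f\ge N/a-C$ for every $N$, and $f$ is proper. This proves existence.

Now let $\Phi,\Phi'$ be any two proper singular expanders with cone potential $\rho$. Their potentials are locally bounded on $M$, since $0\le f\le\sigma_1^*\Phi-\Phi$. The function $\Phi-\log\mu-N_0\ell$ increases along $V$ outside a compact set, so by \eqref{end} it is bounded below. Hence $\Theta-C\le\Phi$. By \eqref{split} we may use the weight $\Theta-C$ in Lemma \ref{compare}, with $U=\Mr$ and $\Psi_t=\Phi_t'$.

The function $b=\log(1+f)$ satisfies \eqref{b}, since $\Delta f\le f$ and $0\le Vf=|\partial f|^2\le f$. So $\beta=b\circ\sigma_{-\log\tau}$ satisfies (b). The set $\{\beta\le L\}$ lies over a compact subset of $M$, and there $\psi\le C+\e\gamma$ by \eqref{split}. This gives (a). Thus $\Phi_t'\le\Phi_t$, and by symmetry $\Phi'=\Phi$.
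\end{proof}

\section{Complete KR expanders with proper potential}

In this section $(M,\omega,f)$ is a non-compact complete GEKRS such that $f$ is proper and $X$ has compact zero set. Fix $c$ larger than all critical values of $f$, and let $\Sigma=\{f=c\}$. The flow $\sigma_s$ identifies $\{f\ge c\}$ with $\Sigma\times[0,\infty)$, and $f\to\infty$ uniformly as $s\to\infty$.

\begin{prop}\label{lelong}
The cone potential $\rho$ is admissible.
\end{prop}

\begin{proof}
Suppose that $\rho\equiv0$, or that $\log\rho$ has a positive Lelong number at a point $x$ with $f(x)\ge c$. Then $\rho\le C|z-x|^\nu$ near such a point $x$, for some $\nu>0$. Lemma \ref{upper} with $\delta=t^{1/\nu}$ gives $\Phi_t(x)\le Ct\log(1/t)$ for small $t$. In other words,
\[
\int_0^sf(\sigma_rx)\,dr=(\sigma_s^*\Phi-\Phi)(x)\le Cs
\]
for large $s$. This contradicts $f(\sigma_rx)\to\infty$.
\end{proof}

To compactify $M$ we use K\"ahler cuts \cite{BGL}. K\"ahler reduction was applied to shrinking solitons in a similar way in \cite{SZ}.

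\begin{prop}\label{cut}
The pair $(M,X)$ has a positive compactification.
\end{prop}

\begin{proof}
The holomorphic isometries preserving the proper function $f$ form a compact group. So the flow of ${\rm Im}\,X$ is dense in a compact torus $\mathbb T$. Let $X_0$ be a holomorphic field with ${\rm Im}\,X_0\in{\rm Lie}(\mathbb T)$, and let $V_0={\rm Re}\,X_0$. It commutes with $V$, so on $\Sigma\times[0,\infty)$ the function $V_0(s)$ does not depend on $s$. Hence $C^{-1}\le V_0(s)\le C$ when the direction of $X_0$ is close to that of $X$, and then $V_0$ is complete. Choose such an $X_0$ which generates an effective $\mathbb C^*$-action. Let $r$ be the flow time of $V_0$ from $\Sigma$. It is comparable to $s$.

We claim that the Hamiltonian $f_0=V_0\Phi$ is proper. Let $\mu_0$ be a $V$-invariant volume form on $\Sigma\times[0,\infty)$ and let $h=\Phi-\log\mu_0$. Then $Vh=f$, so $h/s\to\infty$ uniformly. The function $V_0\log\mu_0$ is $V$-invariant, hence bounded, so $V_0h=f_0+O(1)$. Since $f_0$ increases along $V_0$, we get $f_0\ge(h-C)/r-C\to\infty$.

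Let $\mathbb C^*$ act on $M\times\mathbb C$ with weight one on the last coordinate $w$. We use the weight $\Phi+|w|^2$, whose Hamiltonian $f_0+|w|^2$ is proper. Let $k>\max_{\{f\le c\}}f_0$ be an integer. The orbit of $(x,w)$ meets the level $k$ exactly when $w\ne0$ or the orbit of $x$ meets $\Sigma$. This condition does not involve $k$. So the K\"ahler quotients at these levels are all the same compact complex orbifold
\[
\bar M=M\sqcup D_0,\qquad D_0=\{w=0\}=\Sigma/S^1 .
\]
The action is effective, so $\bar M$ has no orbifold divisors. The bundle $K_M$ with its natural action descends to $K_{\bar M}+D_0$, since a local invariant frame has a simple pole along $D_0$. The reduced K\"ahler form at level $k$ is the curvature of the bundle obtained after twisting the action by the $k$-th character, which is $K_{\bar M}+(k+1)D_0$. By the Kodaira--Baily theorem \cite{Ba}, $\bar M$ is projective and these classes are ample. Quotient singularities are log terminal, and $X$ descends to $\bar M$. We take $D$ to be a Cartier multiple of $D_0$.

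It remains to check (2) in Definition \ref{positive}. A smooth metric on $\mathcal O(D)$ gives a function $\ell'$ which differs from a positive multiple of $r$ by a bounded function near $D$. The function $Vr$ is $V_0$-invariant and positive on $\Sigma$, so it has a positive lower bound. Hence for large $L$ the average $\ell=L^{-1}\int_0^L\ell'\circ\sigma_s\,ds$ satisfies $V\ell=(\ell'\circ\sigma_L-\ell')/L>0$ along $D$. It again comes from a smooth metric on $\mathcal O(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Proposition \ref{cut}. The map in (2) is well defined by Proposition \ref{lelong} and injective by Theorem \ref{unique}. It is surjective by Theorem \ref{existence}, because on a manifold \eqref{grad} and the properness of $f$ imply completeness.
\end{proof}

\section{KR expanders coming out of cones}

\begin{lem}\label{fibration}
The pair $(M,X)$ in Theorem \ref{cones} has a positive compactification.
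\end{lem}

\begin{proof}
Choose a $\mathbb C^*$ in the torus with positive weights on the ideal of $o$, and divide by the kernel of its action on $M$. Let it act with weight one on a new coordinate $w$. Put
\[
\bar Y={\rm Proj}\,\mathcal O(Y)[w],\qquad\bar M=\big((M\times\mathbb C)\setminus(\pi^{-1}(o)\times0)\big)/\mathbb C^* .
\]
Let $F\in\mathcal O(Y)[w]$ be homogeneous of positive degree. Over the chart $\{F\ne0\}$, $\bar M$ is the quotient of the slice $\{F=1\}\subset M\times\mathbb C$ by a finite cyclic group which acts freely in codimension one. The map $\{F=1\}\times\mathbb C^*\to M\times\mathbb C$ is \'etale. So the slice is log terminal with relatively ample canonical class, and the same holds for $\bar M\to\bar Y$.

Choose eigenfunctions $F_i\in\mathcal O(Y)$ of the torus, of the same degree $d$, whose only common zero is $o$. The divisor $D=\{w^d=0\}$ is the pull-back of an ample Cartier divisor on $\bar Y$. Hence $K_{\bar M}+kD$ is ample for large $k$. Take $\ell=\log(1+\sum|F_i|^2)$. If $XF_i=\lambda_iF_i$, then $V\ell\ge\min\lambda_i>0$ along $D$.
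\end{proof}

For the asymptotics we use Y. Wang's parabolic version \cite{Wa} of Savin's small perturbation theorem. Let $h$ be a smooth solution of a degenerate parabolic equation on a cylinder, and suppose that the operator is smooth and uniformly elliptic near the jets of $h$. Then any viscosity solution close enough to $h$ in $L^\infty$ is $C^{2,\alpha}$, and $C^2$-close to $h$, on the half cylinder with the same top. The required closeness depends only on the size of the cylinder and on bounds for $h$ and for the operator.

\begin{lem}\label{asymptotic}
In Lemma \ref{cone}, suppose that $\rho$ is smooth and strictly psh near a point. Then $\omega_t\to\ddb\rho$ smoothly near that point.
\end{lem}

\begin{proof}
On a small coordinate ball $B$, the function $u_t=\Phi_t+n(t\log t-t)$ solves $\dot u=\log\det(u_{i\bar j})$. It converges uniformly to $\rho$, by \eqref{split} and Dini's theorem. For $x$ in a smaller ball and a small fixed $\delta$, the functions $\rho\pm(\delta|z-x|^2+Ct)$ are barriers for a short time. After shrinking $B$ we thus have $|u_t-\rho|\le Ct$. Since $\ddot u\le n/t$, it follows that $\dot u_t\ge(u_{2t}-u_t)/t-n\ge-C$.

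So $u$ also solves $\dot u=\mathcal F(D^2u)$, where $\mathcal F=\max\{\log\det(u_{i\bar j}),-C'\}$ on positive complex Hessians and $\mathcal F=-C'$ otherwise, with $C'$ large. This operator is continuous and degenerate elliptic.

Extend $\ddb\rho$ from a small ball to a K\"ahler metric on a compact torus, and run the KR flow. This gives a solution $h_t$ of the same equation on the ball, smooth up to $t=0$, with $h_0=\rho$. Extend $h$ smoothly to small negative times. Then $\dot h=\mathcal F(D^2h)+g$, where $g$ is smooth and vanishes for $t\ge0$. Setting $u=h$ for $t\le0$ makes $u$ a continuous viscosity solution of this equation.

On cylinders of fixed size with top at time $t_1>0$, $\sup|u-h|\to0$ as $t_1\to0$. By \cite{Wa} and the Schauder estimates, $u$ is smooth across $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}]
The function $\rho\circ\pi$ is continuous, and positive outside the compact set $\pi^{-1}(o)$. So it is admissible. Apply Lemma \ref{fibration}, Theorem \ref{existence} and Lemma \ref{asymptotic}.
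\end{proof}

\section{Appendix: Examples}

\subsection{Expanders on $\mathbb C^n$}

Take $X=a\sum z_i\partial_{z_i}$ with $a>0$, and $\bar M=\mathbb P^n$. The admissible functions are $\rho=(|z|^2e^\phi)^{1/a}$, where $\phi$ is an $\omega_{FS}$-psh function on $\mathbb P^{n-1}$ with zero Lelong numbers. By Theorem \ref{main}, these functions, bounded or not, parametrize all complete GEKRS with vector field $X$ and proper potential. Constant $\phi$ gives the $U(n)$-invariant solitons of \cite{Cao}.

\subsection{Flow through the singularity of a shrinking soliton}

Let $(M^-,\omega^-,f)$ be a complete non-compact gradient shrinking KR soliton. Sun--Zhang \cite{SZ} showed that there is an equivariant projective morphism $M^-\to Y$ with connected fibers onto an affine cone, called its Fano fibration. The next result extends the examples of \cite{FIK, Li}. By the preprint \cite{LZ}, its curvature hypothesis always holds.

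\begin{cor}
Suppose that $M^-\to Y$ is birational and that $\omega^-$ has bounded scalar curvature. At the singular time, the shrinking flow converges as currents to the pull-back of $\ddb\rho$, for a continuous psh function $\rho$ on $Y$. The flow is continued by a unique proper singular KR expander, with the same vector field and cone potential $\rho$, on the canonical model of $Y$.
\end{cor}

\begin{proof}
Normalize ${\rm Ric}(\omega^-)+\ddb f=\omega^-$ and $R+|\partial f|^2=f$. The flow is $e^{-s}\sigma_s^*\omega^-$ at time $-e^{-s}$. We have $\frac d{ds}(e^{-s}f\circ\sigma_s)=-e^{-s}R\circ\sigma_s$. So the limit \eqref{rho} is uniform, and $|f-\rho|\le\sup|R|$. Moreover
\[
e^{-s}\sigma_s^*\omega^-=e^{-s}\omega^-+\ddb\Big(e^{-s}\int_0^sf\circ\sigma_r\,dr\Big)\longrightarrow\ddb\rho .
\]
Thus $\rho$ is continuous and psh, and it descends to $Y$. The potential of a complete shrinking soliton is proper and bounded below \cite{CZ}, so \eqref{homog} shows that $\rho>0$ off $o$. Now apply Theorem \ref{cones}.
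\end{proof}

\subsection{A toric surface of infinite topological type}

\begin{theo}\label{infinite}
There is a complete GEKRS of complex dimension two with proper potential and $b_2=\infty$. In particular it is not quasi-projective.
\end{theo}

\begin{proof}
We take a limit of the solitons in Theorem \ref{cones}, using the Sobolev estimate and the moment map cutoff of \cite[Section 7]{WZ}.

\smallskip\noindent\emph{The polygons.}
Let $\nu_0=(1,0)$, $\nu_1=(0,1)$ and $\nu_{i+1}=3\nu_i-\nu_{i-1}$. Let $M_j$ be the toric surface with cones $\langle\nu_i,\nu_{i+1}\rangle$, $0\le i<j$. It resolves an affine toric surface by a chain of $(-3)$-curves, so $K_{M_j}$ is relatively ample. The increasing union $M=\bigcup M_j$ has $b_2=\infty$. Put $\xi=(1,1)$, $X=z_1\partial_{z_1}+z_2\partial_{z_2}$, $x_i=\log|z_i|^2$, and
\[
P_j=\{y:\nu_i\cdot y\ge1,\ i\le j\},\qquad Q_j=\{y:\xi\cdot y=1,\ \nu_i\cdot y\ge0,\ i\le j\}.
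\]
Let $P=\bigcap P_j$, $Q=\bigcap Q_j$ and $P^N=P\cap\{\xi\cdot y\le N\}$. The vertices $(1,1),(2,1),(5,2),\dots$ of $P$ tend to infinity. So $P_j\cap\{\xi\cdot y\le N\}=P^N$ for large $j$.

The cone over $Q$ is $\{0\le y_1\le\lambda y_2\}$, where $\lambda=(3+\sqrt5)/2$. On the ray $y_1=\lambda y_2$ we have $\nu_i\cdot y\to0$, so $P$ lies in the interior of this cone. Write $h_K$ for the support function of $K$. It follows that, for some $\delta_N>0$,
\begin{equation}\label{decay}
h_{P^N}(x)+\delta_N|x|\le(N+1)\max\{h_Q(x),0\}\le e^{h_Q(x)}+C_N .
\end{equation}

Let $\Phi^j$ be the expander on $M_j$ with cone potential $e^{h_{Q_j}}$, metric $\omega^j$ and potential $f_j$. It is toric by uniqueness. In the frame $d\log z_1\wedge d\log z_2$ it is a convex function $\varphi_j(x)$ with
\[
\det D^2\varphi_j=e^{\varphi_j-f_j},\qquad f_j=\xi\cdot D\varphi_j\ge e^{h_{Q_j}}\ge e^{h_Q}.
\]
The moment map $y=D\varphi_j$ is proper, and $\nu_i\cdot y=1$ on the $i$-th toric divisor. So its image is $P_j$.

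\smallskip\noindent\emph{$C^0$-estimate.}
The cone potentials decrease with $j$. By Lemma \ref{upper}, the weights $\Phi^j$ are therefore locally uniformly bounded above. In particular the Legendre transforms satisfy $u_j\ge-\varphi_j(0)\ge-C$. On $\{f_j\le N\}$ we have $\varphi_j\le h_{P^N}-\inf_{P^N}u_j$. So by \eqref{decay}, for large $j$,
\[
\int_{P^N}(1+|Du_j|^3)\,dy=\int_{\{f_j\le N\}}(1+|x|^3)e^{\varphi_j-f_j}dx\le C_N\exp\big(-\inf_{P^N}u_j\big).
\]
For $N>2$ this bounds both $\inf_{P^N}u_j$ and $\|Du_j\|_{L^3(P^N)}$. By Morrey's inequality $|u_j|\le C_N$ on $P^N$, and so $\varphi_j\ge h_{P^N}-C_N$. For large $N$, $h_{P^N}$ is a locally bounded weight on $K_{M_i}$. Hence the $\Phi^j$ are locally uniformly bounded on $M$. So are the $f_j$, since $0\le f_j\le\sigma_1^*\Phi^j-\Phi^j$.

Take $2<L<N$ such that no vertex of $P$ has $\xi\cdot y\in[L,N]$. Then $P^L$ and $P^N$ have the same inward normals $\nu_0,\dots,\nu_i,-\xi$, and $h_{P^N}-h_{P^L}$ extends to a proper function on $M_i$. If $y=D\varphi_j(x)\in P^L$ and $y'\in P^N$, then $x\cdot(y'-y)\le u_j(y')-u_j(y)\le C_N$. Thus $\{f_j<L\}$ lies in a compact set $K_L\subset M_i$ which is independent of large $j$.

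\smallskip\noindent\emph{$C^2$-estimate.}
Put $v=\Phi^j-\Phi^i$, $T=\tr_{\omega^i}\omega^j$, $S=\tr_{\omega^j}\omega^i$ and $\mathcal L=\Delta_{\omega^j}+V$. On $K_L$ the functions $v$ and $Xv=f_j-f_i$ are bounded, and $(\omega^j)^2=e^{v-Xv}(\omega^i)^2$. Since $X$ is holomorphic, $|\Delta_{\omega^i}(Xv)-XT|\le C(T+1)$. The Aubin--Yau inequality then gives $\mathcal L\log T\ge-CS-C$. We also have
\[
\mathcal Lv\le C-S,\qquad \mathcal Lf_j=f_j,\qquad|\partial f_j|^2\le f_j .
\]
For large $A$, at the maximum of $\log T-Av+2\log(L-f_j)$ on $\{f_j<L\}$ we obtain $S\le C(L-f_j)^{-2}$. Since $T=e^{v-Xv}S$, it follows that $T\le C(L-f_j)^{-2}$ on all of $\{f_j<L\}$.

As $L$ can be arbitrarily large, the metrics $\omega^j$ are locally uniformly bounded above and below on $M$. By (F4), applied to their flows, a subsequence converges locally smoothly to a solution of \eqref{MA} and \eqref{grad} on $M$. Its potential satisfies $\{f<L\}\subset K_L$. So $f$ is proper and the soliton is complete.
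\end{proof}

\end{document}
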